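\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\calclayout

\newcommand{\Sn}{\mathfrak S_n}
\newcommand{\An}{\mathfrak A_n}
\newcommand{\Ex}{\mathbb E}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Spectral Gap of Shuffles with Moves of Bounded Support}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an Aldous-type theorem for every weighted Cayley graph on $\Sn$ or $\An$ whose generators each move at most $s$ points.
If $n$ is large in terms of $s$, then the second-largest eigenvalue is attained only by irreducible representations with at most $\lfloor s/2\rfloor+1$ boxes outside the first row or outside the first column.
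This bound is within one of the best possible.
We also show that, apart from the sign representation, the spectral gap is asymptotically that of two cards.
This proves a conjecture of Kozma and Puder for generators of bounded support, with a constant tending to $1$.
No symmetry or other structure of the generating set is assumed.
\end{abstract}

{\noindent \it Keywords:} spectral gap, non-normal Cayley graph, Aldous's conjecture, card shuffling, orthogonal projection.

{\noindent \it Mathematics Subject Classification (2020):} 60J10; 05C50; 20C30.

\section{Introduction}

The spectrum of a Cayley graph on $\Sn$ splits according to the irreducible representations of $\Sn$, and one would like to know where the second-largest eigenvalue lies.
For transpositions with arbitrary weights, it lies in the standard representation.
This is Aldous's conjecture, proved by Caputo, Liggett and Richthammer~\cite{CLR}.
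Normal generating sets can be studied through characters~\cite{LZ,PP}.
For other generating sets, exact results concern particular families, such as those in~\cite{AKP,GZ2,LXZ}.

Greaves and Zhu~\cite{GZ} recently resolved Fill's gap problem for biased adjacent transpositions by a local analysis of orthogonal projections.
They pointed to the difficulty of locating the second eigenvalue of non-normal Cayley graphs, and suggested that projections might help with other chains on $\Sn$.
In this paper, we treat all generating sets whose elements move a bounded number of points.
For large $n$, we show that the second eigenvalue lies in an explicit list of representations whose length does not depend on $n$.

\subsection{Local shuffles}

For $g\in\Sn$, let $\supp g$ be the set of points of $[n]=\{1,\dots,n\}$ moved by $g$.
Fix $s\ge2$.
An \emph{$s$-local shuffle} is a function $\nu\colon\Sn\to[0,\infty)$ such that $\nu(g)=\nu(g^{-1})$, such that $\nu(g)=0$ whenever $|\supp g|>s$, and such that the elements of positive weight generate $\Sn$ or $\An$.
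Its \emph{Laplacian} is
\[
H:=\sum_{g\in\Sn}\nu(g)(1-g).
\]
When $\nu$ is the indicator of a set $T$, the adjacency operator of the Cayley graph is $|T|-H$.

For a partition $\lambda$ of $n$, let $V_\lambda$ be the corresponding irreducible representation, and let $\mu_\lambda$ be the least eigenvalue of $H$ on $V_\lambda$.
Thus $\mu_{(n)}=0$ and $\mu_{(1^n)}=2\nu_{\rm odd}$, where $\nu_{\rm odd}$ is the total weight of the odd permutations.
The \emph{spectral gap} $\gap(\nu)$ is the minimum of $\mu_\lambda$ over $\lambda\ne(n)$, where $(1^n)$ is also omitted if the group generated is $\An$.
Writing $\lambda'$ for the conjugate partition, define the \emph{depth} of $\lambda$ by
\[
d(\lambda):=\min\{n-\lambda_1,\ n-\lambda_1'\}.
\]
Finally, the \emph{two-card gap} is
\[
\gamma:=\min\{\mu_{(n-1,1)},\ \mu_{(n-2,2)},\ \mu_{(n-2,1,1)}\}.
\]
This is the spectral gap of the induced walk on ordered pairs of distinct points, and $0<\gap(\nu)\le\gamma$.

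\subsection{Main results}

In the following statements, the constants do not depend on $\nu$.

\begin{theorem}\label{thm:main}
For each $s\ge2$ there exist $c>0$ and $n_0$ such that, for every $s$-local shuffle on $n\ge n_0$ points,
\[
\mu_\lambda\ge(1+c)\gamma\qquad\text{whenever }d(\lambda)\ge\lfloor s/2\rfloor+2 .
\]
In particular, every irreducible representation that attains the spectral gap has depth at most $\lfloor s/2\rfloor+1$.
\end{theorem}

The bound on the depth can be lowered by at most one.

\begin{theorem}\label{thm:sharp}
Let $w=\lfloor s/2\rfloor$ and $n>2w$.
There is an $s$-local shuffle on $n$ points whose spectral gap is attained only by $V_{(n-w,w)}$.
\end{theorem}

Two cards therefore do not determine the gap exactly.
They do determine it asymptotically.

\begin{theorem}\label{thm:two}
For each $s\ge2$ and $\varepsilon>0$ there exists $n_0$ such that, for every $s$-local shuffle on $n\ge n_0$ points, $\mu_\lambda\ge(1-\varepsilon)\gamma$ whenever $d(\lambda)\ge1$.
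Hence, as $n\to\infty$,
\[
\gap(\nu)=(1-o(1))\cdot
\begin{cases}
\gamma,&\text{if $\nu$ generates $\An$},\\
\min\{\gamma,2\nu_{\rm odd}\},&\text{if $\nu$ generates $\Sn$}.
\end{cases}
\]
\end{theorem}

One card is not enough here, since almost all of the weight may lie on a transitive group that preserves a partition into pairs.

Kozma and Puder conjectured that, for every symmetric non-negative weight on $\Sn$, the representations of bounded depth determine the spectral gap up to a constant factor; see~\cite{PP}.
Theorem~\ref{thm:two} proves this for weights of bounded support.
Hermon and Pymar~\cite{HP} had compared $k$ cards with two cards for general shuffles, in a regime where $k$ is small compared with $n$.
For exchange models with continuous energies, an exact reduction to two particles was proved by Caputo, Quattropani and Sau~\cite{CQS}.

Theorems~\ref{thm:main} and~\ref{thm:two} rely on the following estimate, which holds at every depth.

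\begin{theorem}\label{thm:linear}
For each $s\ge2$ there exist $c_0>0$ and $n_0$ such that, for every $s$-local shuffle on $n\ge n_0$ points, $\mu_\lambda\ge c_0\,d(\lambda)\,\gamma$ for all $\lambda$.
\end{theorem}

For transpositions, estimates that grow with $n-\lambda_1$ have been studied by Alon and Kozma~\cite{AK}, Hermon and Salez~\cite{HS}, Hermon, Kozma and Salez~\cite{HKS}, and Alon~\cite{A}.

\subsection{Proof strategy}

To prove Theorem~\ref{thm:linear}, we take an eigenvector $f$ with a small eigenvalue.
Using the two-card gap and commutators, we partition $[n]$ into blocks whose alternating groups nearly fix $f$.
We then show that running the shuffle and applying the orthogonal projections attached to these blocks is a strong contraction.
The contraction is measured on multilinear forms, in the supremum norm, and comes from an inequality for three vectors.

It remains to treat bounded depth, where $f$ is a function of boundedly many cards.
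We split the configurations of these cards into two kinds.
In the first, some group of cards moves almost independently of the others, and two gaps add up.
In the second, all the cards form one cluster.
A move displaces at most $s/2$ points of a cluster, so a cluster of $\lfloor s/2\rfloor+2$ cards always keeps a pair of positions.
This makes it decay strictly faster than two cards do.

Several ingredients are classical.
Producing $3$-cycles as commutators goes back to Bochert; see also~\cite{BBS}.
Lemma~\ref{lem:local}(b) is in the spirit of Finner's inequality~\cite{Fi}.
The phenomenon behind Lemma~\ref{lem:three} is due to Carando and Rodr\'iguez~\cite{CR}, and the first-order condition in Lemma~\ref{lem:contract} is a standard moment-map computation.
The splitting into clusters is modelled on the HVZ theorem for Schr\"odinger operators~\cite{RS}.

\subsection{Consequences and outlook}

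By Theorem~\ref{thm:main}, the exact spectral gap of a local shuffle can be read off from matrices of order at most $n^{\lfloor s/2\rfloor+1}$.
Theorem~\ref{thm:linear} shows that the whole deck mixes, up to parity, in time $O_s(\gamma^{-1}\log n)$.
Let $\sigma_t$ be the random permutation that starts at the identity and jumps from $\sigma$ to $g\sigma$ at rate $\nu(g)$.

\begin{corollary}\label{cor:mix}
With $c_0$ and $n_0$ as in Theorem~\ref{thm:linear}, let $n\ge n_0$ and $t\ge 3\log n/(c_0\gamma)$.
Then, for every $g\in\Sn$,
\[
\bigl|\,n!\,\mathbb P(\sigma_t=g)-1-\sgn(g)e^{-2\nu_{\rm odd}t}\bigr|\le\frac2{n-1}.
\]
\end{corollary}

Our constants depend very badly on $s$, and we have not tried to improve them.
For $s=2$, the theorem of~\cite{CLR} is stronger than Theorem~\ref{thm:main}, since it gives depth $1$ for every $n$.
We do not know whether $\lfloor s/2\rfloor$ is the correct bound in general.
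The results here do not settle the conjecture of Kozma and Puder for unbounded supports, or Caputo's conjecture on hypergraphs~\cite{AKP}.

\section{Moves and projections}

Fix an $s$-local shuffle $\nu$.
In every representation we write $P_t:=e^{-tH}=\Ex\,\sigma_t$.
We use the standard representation theory of $\Sn$, for which we refer to~\cite{Fu}.
In particular, $V_{\lambda'}\cong V_\lambda\otimes\sgn$, and $V_\lambda$ occurs in the permutation representation on ordered $k$-tuples of distinct points if and only if $n-\lambda_1\le k$.

Let $\Omega$ be the set of points, of unordered pairs, or of ordered pairs of distinct points.
Every $\Phi\colon\Omega\to\mathbb R$, with mean $\bar\Phi$, satisfies
\begin{equation}\label{eqn:poincare}
\gamma\sum_{\omega}(\Phi(\omega)-\bar\Phi)^2\le\langle\Phi,H\Phi\rangle=\frac12\sum_g\nu(g)\sum_\omega(\Phi(g\omega)-\Phi(\omega))^2 .
\end{equation}

\subsection{Two consequences of locality}

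\begin{lemma}\label{lem:local}
Let $T\ge0$.
\begin{itemize}
\item[(a)] If $C\subseteq[n]$ and $w$ maps $[n]$ to a Euclidean space, then
\[
\Ex\Bigl|\sum_{y\in C}w(\sigma_Ty)\Bigr|^2\le|C|\sum_{y\in C}|P_Tw(y)|^2+s\sum_{y\in C}P_T|w|^2(y).
\]
\item[(b)] Let $\mathcal C$ be a partition of $[n]$.
For $C\in\mathcal C$, let $\Psi_C(\sigma)\ge0$ depend only on the restriction of $\sigma$ to $C$.
Then
\[
\Ex\prod_{C}\Psi_C(\sigma_T)\le\prod_C\bigl(\Ex\,\Psi_C(\sigma_T)^s\bigr)^{1/s}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) The processes $P_{T-t}w(\sigma_ty)$, for $y\in C$, are martingales, and at most $s$ of them jump at once.
By Cauchy--Schwarz, the variance of their sum at time $T$ is at most $s$ times the sum of their variances.
This gives the second term.
The first term bounds the square of the mean.

(b) We may assume that each $\Psi_C$ is positive.
Put $w_C(t,\sigma):=\Ex[\Psi_C(\sigma_T)^s\mid\sigma_t=\sigma]$, which depends only on $t$ and $\sigma|_C$, and put $U:=\prod_Cw_C^{1/s}$.
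For a move $g$, at most $s$ of the ratios $r_C:=w_C(t,g\sigma)/w_C(t,\sigma)$ differ from $1$.
The inequality of arithmetic and geometric means gives $\prod_Cr_C^{1/s}-1\le\frac1s\sum_C(r_C-1)$.
If $\mathcal L$ is the generator of $\sigma_t$, it follows that
\[
(\partial_t+\mathcal L)U\le\frac Us\sum_C\frac{(\partial_t+\mathcal L)w_C}{w_C}=0.
\]
Hence $U(t,\sigma_t)$ is a supermartingale.
\end{proof}

\subsection{Nearly invariant blocks}

Let $f$ be a unit eigenvector of $H$, with eigenvalue $\mu$, in a unitary representation of $\Sn$.
Put $\ell(h):=\|f-hf\|$.
Then $\ell(h^{-1})=\ell(h)$ and $\ell(hh')\le\ell(h)+\ell(h')$, and $\sum_g\nu(g)\ell(g)^2=2\mu$.
Consequently,
\begin{equation}\label{eqn:energy}
e_x:=\sum_{g:\,gx\ne x}\nu(g)\ell(g)^2\qquad\text{satisfies}\qquad\sum_xe_x\le2s\mu .
\end{equation}

We first show that a typical point can be moved cheaply while any prescribed small set is kept fixed.
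For $r\ge0$, put $S_r:=2^rs$.
For $x\notin Y$, define
\begin{align*}
\rho_r(x,Y)&:=\min\{\ell(h):hx\ne x,\ |\supp h|\le S_r,\ Y\cap\supp h=\emptyset\},\\
b_r(x)&:=\max\{\rho_r(x,Y):|Y|\le r,\ x\notin Y\}.
\end{align*}
Conjugating $h$ by $g$ shows that $|\rho_r(gx,gY)-\rho_r(x,Y)|\le2\ell(g)$, and hence $|b_r(gx)-b_r(x)|\le2\ell(g)$.

\begin{lemma}\label{lem:avoid}
If $n$ is large in terms of $s$ and $r$, then $\sum_xb_r(x)^2\le A_r\mu/\gamma$, where $A_r$ depends only on $s$ and $r$.
\end{lemma}

\begin{proof}
Applying \eqref{eqn:poincare} to the indicator of $x$ shows that the moves displacing $x$ have total weight at least $\gamma/2$.
Thus $b_0(x)^2\le2e_x/\gamma$, and the case $r=0$ follows from \eqref{eqn:energy}.

For the inductive step, define, for $x\ne y$,
\[
\Phi(x,y):=\Bigl(\max_{|Y|\le r,\ x\notin Y}\rho_{r+1}(x,Y\cup\{y\})-4b_r(x)\Bigr)_+ .
\]
Then $b_{r+1}(x)\le4b_r(x)+\max_y\Phi(x,y)$, so it suffices to bound $\sum\Phi^2$.
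Note that $|\Phi(gx,gy)-\Phi(x,y)|\le10\ell(g)$.
If $\Phi(x,y)>0$, we call a set $Y$ attaining the maximum a \emph{witness}.
We claim that each point lies in at most $\Delta=\Delta(s,r)$ pairs of the support of $\Phi$.

First fix $x$.
For each $Y'$ with $|Y'|\le r$ and $x\notin Y'$, fix $h_{Y'}$ attaining $\rho_r(x,Y')$.
Suppose that $\Phi(x,y)>0$, with witness $Y$.
Start from $Y'=\emptyset$ and, as long as $\supp h_{Y'}$ meets $Y$, add a point of the intersection to $Y'$.
After at most $r$ steps, $\supp h_{Y'}$ misses $Y$.
It must then contain $y$, since $\ell(h_{Y'})\le b_r(x)$.
There are at most $S_r$ choices at each step, so there are at most $(r+1)S_r^{r+1}$ possibilities for $y$.

Now fix $y$, and suppose that $\Phi(x_i,y)>0$ for many distinct points $x_i$, with witnesses $Y_i$.
Let $h_i$ attain $\rho_r(x_i,Y_i)$, and put $D_i:=\supp h_i\cup Y_i\cup\{y\}$.
These sets have bounded size.
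Since $x_i\in D_i$, each of them is repeated a bounded number of times.
The sunflower lemma~\cite{ER} states that a sufficiently large family of sets of bounded size contains any prescribed number of members whose pairwise intersections are all equal.
Pass to such a subfamily, with common intersection $K\ni y$, and discard the indices with $x_i\in K$.
By the pigeonhole principle, we find three indices $0,1,2$ such that, for every $z\in K$, the three points $h_i^{-1}z$ either coincide or all lie outside $K$.
Label them so that $b_r(x_0)$ is the largest of the three values $b_r(x_i)$.

Put $u:=h_1h_0^{-1}$ and $h:=h_2^{-1}uh_2$, so that $\supp h=h_2^{-1}(\supp u)$.
The points of $\supp u\setminus K$ are fixed by $h_2$.
If $z\in K\cap\supp u$, then $h_0^{-1}z\ne h_1^{-1}z$, so $h_2^{-1}z\in\supp h_2\setminus K$.
Therefore
\[
\supp h\subseteq(\supp h_0\cup\supp h_1\cup\supp h_2)\setminus K,
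\]
and this set misses $Y_0\cup\{y\}$.
Moreover, $h$ moves $x_0$, because $h_0$ does and $h_1,h_2$ do not.
Since $|\supp h|\le2S_r$ and $\ell(h)\le4b_r(x_0)$, this contradicts the choice of $Y_0$.
The claim follows.

For large $n$, the function $\Phi$ vanishes on at least half of all pairs, so $\sum\Phi^2\le2\sum(\Phi-\bar\Phi)^2$.
In the sum on the right of \eqref{eqn:poincare}, a term is zero unless $g$ moves $x$ or $y$ and one of $(x,y)$, $(gx,gy)$ lies in the support of $\Phi$.
By the symmetry of $\nu$,
\[
\gamma\sum\Phi^2\le200\sum_{\Phi(x,y)>0}(e_x+e_y)\le400\Delta s\mu .\qedhere
\]
\end{proof}

For $C\subseteq[n]$, let $\mathsf E_C^+$ and $\mathsf E_C^-$ be the orthogonal projections onto the vectors on which $\Sym(C)$ acts trivially and by the sign, respectively.
For $|C|\ge2$, their sum is the average of the elements of $\Alt(C)$.

\begin{lemma}\label{lem:blocks}
Let $m\ge3$, and let $n$ be large in terms of $s$ and $m$.
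There is a partition $\mathcal C$ of $[n]$ into blocks of size at least $m$ and less than $2m$ such that
\[
\sum_{C\in\mathcal C}\langle f,(1-\mathsf E_C^+-\mathsf E_C^-)f\rangle\le A\mu/\gamma,
\]
where $A$ depends only on $s$ and $m$.
\end{lemma}

\begin{proof}
Put $r_1:=0$ and $r_{i+1}:=r_i+S_{r_i}$.
Given $x$, choose $h_1,\dots,h_{m-1}$ in turn so that $h_i$ moves $x$, fixes every other point moved by $h_1,\dots,h_{i-1}$, moves at most $S_{r_i}$ points, and has $\ell(h_i)\le b_{r_i}(x)$.
For $i\ge2$, the supports of $h_1$ and $h_i$ meet only in $x$, so $h_1h_ih_1^{-1}h_i^{-1}$ is a $3$-cycle on $\{x,h_1x,h_ix\}$.
These $3$-cycles generate $\Alt(C_x)$, where $C_x:=\{x,h_1x,\dots,h_{m-1}x\}$.
Put $a(x):=\max\{\ell(h):h\in\Alt(C_x)\}$.
Word lengths in $\Alt(C_x)$ are bounded in terms of $m$, so Lemma~\ref{lem:avoid} gives $\sum_xa(x)^2\le A'\mu/\gamma$ with $A'=A'(s,m)$.

Go through the points $x$ in increasing order of $a(x)$, and select $C_x$ if it misses all the sets selected earlier.
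Assign each point $y$ outside the selected sets to a selected $C_x$ that meets $C_y$ and has $a(x)\le a(y)$.
Split each selected $C_x$, together with the points assigned to it, into blocks of size in $[m,2m)$.

For such a block $C$, the group $\Alt(C)$ lies in the group generated by $\Alt(C_x)$ and the groups $\Alt(C_y)$ with $y\in C\setminus C_x$.
That group moves at most $2m^2$ points.
Hence there is a point $y\in C$ with $\ell(h)\le La(y)$ for all $h\in\Alt(C)$, where $L=L(m)$; if $C=C_x$, take $y=x$.
Averaging over $h$ gives $\|(1-\mathsf E_C^+-\mathsf E_C^-)f\|\le La(y)$.
Now square and sum over the blocks.
\end{proof}

\subsection{A lemma on symmetric trilinear forms}

The norm $\|F\|$ of a multilinear form on $\mathbb C^n$ is the maximum of $|F|$ on tuples of unit vectors.

\begin{lemma}\label{lem:three}
Let $G$ be a symmetric complex trilinear form with $\|G\|\le1$.
For unit vectors $x,y,z$,
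\[
|G(x,y,z)|\le\exp\bigl(-(1-|\langle x,y\rangle|^2)/140\bigr).
\]
\end{lemma}

\begin{proof}
We may assume that $x,y$ are linearly independent and that $\langle x,y\rangle=\cos2\phi$ with $0<\phi\le\pi/4$.
Write $p=\cos\phi$ and $q=\sin\phi$.
Then $x=pu+qv$ and $y=pu-qv$ for orthonormal vectors $u,v$, so
\begin{equation}\label{eqn:polar}
G(x,y,\cdot)=p^2G(u,u,\cdot)-q^2G(v,v,\cdot).
\end{equation}
For the two unit vectors $w=pu\pm iqv$, we have $G(w,w,\cdot)=G(x,y,\cdot)\pm2ipq\,G(u,v,\cdot)$.
Put $b:=pq\|G(u,v,\cdot)\|$.
The parallelogram law gives $\|G(x,y,\cdot)\|^2+4b^2\le1$.

Suppose first that $\phi\ge\pi/8$.
If $b\ge1/8$, then $|G(x,y,x)|\le\sqrt{15/16}<0.97$.
If $b\le1/8$, then \eqref{eqn:polar} and Cauchy--Schwarz give
\[
|G(x,y,x)|\le p^3+q^3+pq\,|pG(u,v,u)-qG(u,v,v)|\le p^3+q^3+b<0.97,
\]
since $p^3+q^3<0.845$ on $[\pi/8,\pi/4]$.
We have shown that $|G(x,x,y)|\le0.97$ for all unit vectors with $|\langle x,y\rangle|^2\le1/2$.

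In general, one of $|\langle u,z\rangle|^2$ and $|\langle v,z\rangle|^2$ is at most $1/2$.
Since $q\le p$, equation \eqref{eqn:polar} now gives $|G(x,y,z)|\le1-0.03q^2$.
Finally, $1-|\langle x,y\rangle|^2=4p^2q^2\le4q^2$.
\end{proof}

Given unit vectors $\theta_1,\dots,\theta_n\in\mathbb C^n$, put $v_y:=\theta_y\theta_y^*$.
We regard these matrices as unit vectors for the Hilbert--Schmidt inner product, so $|v_y-v_z|^2=2(1-|\langle\theta_y,\theta_z\rangle|^2)$.
For $C\subseteq[n]$ and $\sigma\in\Sn$, define
\[
\bar v_C(\sigma):=\frac1{|C|}\sum_{y\in C}v_{\sigma y},\qquad
\Var_C(\sigma):=\sum_{y\in C}|v_{\sigma y}-\bar v_C(\sigma)|^2 .
\]

\begin{lemma}\label{lem:contract}
Let $\mathcal C$ be a partition of $[n]$ into blocks of size at least $3$.
Let $\alpha,\beta,T\ge0$, let $\chi\in\{1,\sgn\}$, and let $\kappa$ be a partition of $n$.
Consider the operators $P:=\Ex[\chi(\sigma_T)\sigma_T]$ and $Q:=\prod_C(\alpha+\beta\mathsf E_C^+)$ on $V_\kappa$.
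There are unit vectors $\theta_y$ with $\sum_yv_y=\operatorname{diag}(\kappa_1,\dots,\kappa_n)$ for which the spectral radius of $PQ$ is at most
\[
\prod_{C}\Bigl(\Ex\bigl(\alpha+\beta e^{-\Var_C(\sigma_T)/560}\bigr)^s\Bigr)^{1/s}.
\]
\end{lemma}

\begin{proof}
The group $\Sn$ acts on $n$-linear forms by $(\sigma F)(\theta)=F(\theta_{\sigma1},\dots,\theta_{\sigma n})$.
To a filling of the diagram of $\kappa$ by $[n]$, attach the product, over its columns $J$, of the determinants $\det(\theta_y(j))_{y\in J,\,j\le|J|}$.
These forms span a copy of $V_\kappa$.
Each $F$ in this copy satisfies
\begin{equation}\label{eqn:borel}
F(b\theta_1,\dots,b\theta_n)=\prod_jb_{jj}^{\kappa_j}\,F(\theta)\qquad\text{for lower triangular }b .
\end{equation}

Let $F$ be an eigenvector of $PQ$ for an eigenvalue of greatest modulus.
Normalise it so that $\|F\|=1$, and choose unit vectors with $|F(\theta)|=1$.
For lower triangular $E$, the function $|F(e^{zE}\theta)|/\prod_y|e^{zE}\theta_y|$ of $z\in\mathbb C$ is maximal at $z=0$.
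Differentiating and using \eqref{eqn:borel}, we find that $\sum_j\kappa_jE_{jj}=\operatorname{tr}(E\sum_yv_y)$.
Since $\sum_yv_y$ is Hermitian, it equals $\operatorname{diag}(\kappa)$.

Fix $\sigma$ and a block $C$.
The average of $1-|\langle\theta_{\sigma y},\theta_{\sigma z}\rangle|^2$ over distinct $y,z\in C$ is $\Var_C(\sigma)/(|C|-1)$.
Since $\lfloor|C|/3\rfloor\ge(|C|-1)/4$, there are disjoint ordered triples $(y,z,z')$ in $C$ over which this quantity sums to at least $\Var_C(\sigma)/4$.

For $\mathcal A\subseteq\mathcal C$, the form $\prod_{C\in\mathcal A}\mathsf E_C^+F$ has norm at most $1$ and is symmetric in the variables of each $C\in\mathcal A$.
Substitute the vectors $\theta_{\sigma y}$ one triple at a time, applying Lemma~\ref{lem:three} at each step.
The value of the form at $(\theta_{\sigma1},\dots,\theta_{\sigma n})$ is then seen to have modulus at most $\prod_{C\in\mathcal A}e^{-\Var_C(\sigma)/560}$.
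Expanding $Q$ gives
\[
|(PQF)(\theta)|\le\Ex\prod_C\bigl(\alpha+\beta e^{-\Var_C(\sigma_T)/560}\bigr).
\]
The left side is the spectral radius, and Lemma~\ref{lem:local}(b) completes the proof.
\end{proof}

\section{Spectral gap and depth}

\subsection{A lower bound at every depth}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Put $\delta:=1/(40000s)$, and fix $m=m(s)$ so large that
\begin{equation}\label{eqn:m}
m\ge\frac{2s+4}\delta,\qquad e^{-\delta m/1120}+\frac{32(s+1)}{\delta^2m}\le\frac{e^{-s}}4 .
\end{equation}
Define $T$ by $e^{-2\gamma T}=1/m$.
Let $f\in V_\lambda$ be a unit eigenvector with eigenvalue $\mu=\mu_\lambda$, and let $\mathcal C$ be given by Lemma~\ref{lem:blocks}.
Put $N:=|\mathcal C|\ge n/(2m)$ and $N_\pm:=\sum_C\mathsf E_C^\pm$.

We may view $f$ as a vector of $V_\kappa$, where $(\kappa,\chi)$ is either $(\lambda,1)$ or $(\lambda',\sgn)$.
The operator $e^{-TH}$ then becomes the operator $P$ of Lemma~\ref{lem:contract}.
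The second choice interchanges $N_+$ and $N_-$.
In either case, we write $N_\pm$ for the operators on $V_\kappa$, and
\begin{equation}\label{eqn:defect}
\langle f,(N-N_+-N_-)f\rangle\le A\mu/\gamma .
\end{equation}
If $Q=e^X$ with $X$ self-adjoint, then Jensen's inequality gives
\begin{equation}\label{eqn:jensen}
e^{\langle f,Xf\rangle-\mu T}\le\langle f,P^{1/2}QP^{1/2}f\rangle\le\text{spectral radius of }PQ .
\end{equation}

Put $k:=n-\kappa_1$.
For vectors $\theta_y$ as in Lemma~\ref{lem:contract}, let $\bar v$ be the mean of the $v_y$ and put $w(y):=v_y-\bar v$.
Then $|w|^2\le2$, and
\[
K:=\sum_y|w(y)|^2=n(1-|\bar v|^2)=n-\frac1n\sum_j\kappa_j^2\in[k,2k].
\]
We have $\Var_C(\sigma_T)=U_C-Z_C$, where
\[
U_C:=\sum_{y\in C}|w(\sigma_Ty)|^2,\qquad Z_C:=|C|\,|\bar v_C(\sigma_T)-\bar v|^2 .
\]
Since $w$ has mean zero, $\sum_y|P_Tw(y)|^2\le K/m$.
Lemma~\ref{lem:local}(a) therefore gives
\begin{equation}\label{eqn:Z}
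\sum_C\Ex Z_C\le(s+1)K/m .
\end{equation}

First, suppose that $1\le d(\lambda)\le\delta n$, and choose $\kappa$ so that $k=d(\lambda)$.
Take $X=N_+-N$, so that $\alpha=e^{-1}$ and $\beta=1-e^{-1}$.
Clearly $\sum_C\Ex U_C=K$.
The function $u=|w|^2$ satisfies $\sum u^2\le2K$ and $\sum(P_Tu)^2\le K^2/n+2K/m$.
Lemma~\ref{lem:local}(a), applied to $u$, gives
\[
\sum_C\Ex U_C^2\le K\Bigl(\frac{2mK}n+4+2s\Bigr)\le DK,\qquad D:=5\delta m .
\]
Since $D\ge1$, we have $\min\{1,U\}\ge(U-U^2/(4D))/D$ for $U\ge0$.
Together with \eqref{eqn:Z}, this yields
\[
\sum_C\Ex\min\{1,\Var_C(\sigma_T)\}\ge\frac{3K}{4D}-\frac{(s+1)K}m\ge\frac{5000sk}m .
\]
For $x\ge0$, we have $(\alpha+\beta e^{-x/560})^s\le1-\min\{1,x\}/1200$.
By Lemma~\ref{lem:contract}, the spectral radius of $PQ$ is at most $e^{-4k/m}$.

If a non-zero vector of $V_\kappa$ is alternating in $j$ of the blocks, then Pieri's rule gives $j(m-1)\le k$.
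Hence $N_-\le2k/m$, and \eqref{eqn:defect} gives $\langle f,Xf\rangle\ge-A\mu/\gamma-2k/m$.
By \eqref{eqn:jensen},
\[
\mu\,(T+A/\gamma)\ge2d(\lambda)/m .
\]

Now suppose that $d(\lambda)>\delta n$, and take either choice of $\kappa$.
Take $X=N_+$, so that $\alpha=1$ and $\beta=e-1$.
Here $1-|\bar v|^2\ge\delta$.
If $|\bar v_C(\sigma_T)-\bar v|\le\delta/4$, then $\Var_C(\sigma_T)=|C|(1-|\bar v_C(\sigma_T)|^2)\ge\delta m/2$.
By \eqref{eqn:Z} and Markov's inequality, the expected number of blocks for which this hypothesis fails is at most $16(s+1)n/(\delta m)^2$.
Thus \eqref{eqn:m} gives
\[
\sum_C\Ex\,e^{-\Var_C(\sigma_T)/560}\le e^{-s}N/4 .
\]
Since $(1+(e-1)x)^s\le1+e^sx$ on $[0,1]$, the spectral radius of $PQ$ is at most $e^{N/4}$.
By \eqref{eqn:jensen}, we have $\langle f,N_+f\rangle\le\mu T+N/4$.
The other choice of $\kappa$ gives the same bound for $N_-$.
Now \eqref{eqn:defect} yields
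\[
\mu\,(2T+A/\gamma)\ge N/2\ge n/(4m).
\]
As $2\gamma T=\log m$, the theorem holds with $c_0=1/(4m(A+\log m))$.
\end{proof}

\subsection{Representations of bounded depth}

Fix $k\ge1$ and $\chi\in\{1,\sgn\}$.
For $B\subseteq[k]$, let $X_B$ be the set of injections $B\to[n]$; the set $X_\emptyset$ has one element.
Let $\mathcal H_B$ be $\ell^2(X_B)$ with the action $g\,\mathbf e_x=\chi(g)\mathbf e_{gx}$.
Let $\mathcal H_B'$ be $\ell^2(X_{[k]\setminus B})$ with the ordinary permutation action.
Extension by zero embeds $\mathcal H_{[k]}$ as a subrepresentation of $\mathcal H_B\otimes\mathcal H_B'$.
On this tensor product, $P_t$ moves the two groups of cards together, whereas $P_t\otimes P_t$ moves them independently.

Fix $t>0$.
For $x_B\in X_B$ and $z\in[n]$, define the \emph{influence}
\[
I_B(x_B,z):=\Ex\int_0^t\sum_{g:\,\sigma_uz\in\supp g}\nu(g)\,\|P_{t-u}(1-g)\sigma_u\mathbf e_{x_B}\|^2\,du,
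\]
where the norm is that of $\mathcal H_B$.
The martingale $P_{t-u}\sigma_u\mathbf e_{x_B}$, for $0\le u\le t$, ends at a unit vector, so its expected quadratic variation is at most $1$.
Each $g$ is counted for at most $s$ values of $z$, and hence
\begin{equation}\label{eqn:influence}
\sum_zI_B(x_B,z)\le s .
\end{equation}

\begin{lemma}\label{lem:decouple}
Let $B\subsetneq[k]$ and $\mathcal F\subseteq X_B$.
Suppose that, for every $\sigma\in\Sn$ and every $g$ with $\nu(g)>0$, at most $M$ elements $x_B\in\mathcal F$ have $(1-g)\sigma\mathbf e_{x_B}\ne0$.
Let $\varphi\in\mathcal H_{[k]}$ be supported on tuples $x$ with $x_B\in\mathcal F$ and $I_B(x_B,x_j)\le\delta$ for all $j\notin B$.
Then
\[
\|P_t\varphi-(P_t\otimes P_t)\varphi\|^2\le kM\delta\|\varphi\|^2 .
\]
\end{lemma}

\begin{proof}
On the tensor product, $H=H\otimes1+1\otimes H-J$, where $J:=\sum_g\nu(g)(1-g)\otimes(1-g)$.
Thus $P_t-P_t\otimes P_t=\int_0^t(P_{t-u}\otimes P_{t-u})JP_u\,du$.
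Let $R_g$ be the projection of $\mathcal H_B'$ onto the span of the tuples moved by $g$, so that $1-g=(1-g)R_g$ on $\mathcal H_B'$.
For a unit vector $\psi$, the inner product $\langle\psi,(P_t-P_t\otimes P_t)\varphi\rangle$ equals
\[
\Ex\int_0^t\sum_g\nu(g)\Bigl\langle\bigl(1\otimes(1-g^{-1})P_{t-u}\bigr)\psi,\ \bigl(P_{t-u}(1-g)\otimes R_g\bigr)\sigma_u\varphi\Bigr\rangle\,du .
\]
We apply Cauchy--Schwarz.
The contribution of the left-hand vectors is
\[
\int_0^t2\langle\psi,(1\otimes HP_{2u})\psi\rangle\,du\le1 .
\]
In the right-hand vector, different values of $x_{[k]\setminus B}$ give orthogonal terms, and for each such value at most $M$ values of $x_B$ contribute.
Its squared norm is therefore at most
\[
M\sum_x|\varphi(x)|^2\sum_{j\notin B}\mathbf 1_{\{\sigma_ux_j\in\supp g\}}\|P_{t-u}(1-g)\sigma_u\mathbf e_{x_B}\|^2 .
\]
Summing over $g$, integrating and taking the expectation gives at most $kM\delta\|\varphi\|^2$.
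\end{proof}

The next lemma is the source of the threshold in Theorem~\ref{thm:main}.
Put $c_*:=1/(2\,s!\,4^{s!})$, and define
\[
a_k:=\begin{cases}1+c_*/k^2,&\text{if }k\ge\lfloor s/2\rfloor+2,\\ 1,&\text{otherwise}.\end{cases}
\]

\begin{lemma}\label{lem:pairs}
Let $k\ge2$.
Every non-negative function $\varphi$ on the $k$-subsets of $[n]$ satisfies
\[
\langle\varphi,H\varphi\rangle\ge a_k\gamma\bigl(\|\varphi\|_2^2-(k/n)^2\|\varphi\|_1^2\bigr).
\]
\end{lemma}

\begin{proof}
For an unordered pair $e$, put $u(e):=(\sum_{Z\supseteq e}\varphi(Z)^2)^{1/2}$.
Then $\|u\|_2^2=\binom k2\|\varphi\|_2^2$ and $\|u\|_1\le\binom k2\|\varphi\|_1$.
By \eqref{eqn:poincare}, it suffices to prove, for each $g$ moving at most $s$ points, that
\begin{equation}\label{eqn:pairs}
\sum_e(u(ge)-u(e))^2\le\Bigl(\binom k2-c\Bigr)\sum_Z(\varphi(gZ)-\varphi(Z))^2,
\end{equation}
with $c=0$ in general and with $c=c_*$ when $k\ge\lfloor s/2\rfloor+2$.

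The numbers $u(e)$ and $u(ge)$ are the norms of the vectors $\mathbf a=(\varphi(Z))_{Z\supseteq e}$ and $\mathbf a'=(\varphi(gZ))_{Z\supseteq e}$.
For any partition of the coordinates into groups $G$, the triangle inequality gives
\[
(|\mathbf a|-|\mathbf a'|)^2\le\sum_G(|\mathbf a_G|-|\mathbf a_G'|)^2 .
\]
Groups of size one give \eqref{eqn:pairs} with $c=0$.

Now let $k\ge\lfloor s/2\rfloor+2$.
The sets $Z\setminus gZ$ and $gZ\setminus Z$ are disjoint subsets of $\supp g$ of equal size, so $|Z\cap gZ|\ge2$ for every $Z$.
Consider an orbit $Z_i=g^iZ_0$ of length $p$, where $2\le p\le s!$, on which $\varphi$ is not identically zero.
Put $\varphi_i:=\varphi(Z_i)$.
By homogeneity, we may assume that $\varphi_0=\max_i\varphi_i=1$.
Let $\eta:=\max_i|\varphi_i^2-\varphi_{i-1}\varphi_{i+1}|$.
Then $\varphi_{i+1}\ge\varphi_i^2-\eta$, so $1-\varphi_{i+1}\le2(1-\varphi_i)+\eta$.
Hence $1-\varphi_i\le2^i\eta$ for $0\le i\le p$, and
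\[
\sum_{i=0}^{p-1}(\varphi_{i+1}-\varphi_i)^2\le p\,4^p\eta^2 .
\]

Take an index $i$ attaining $\eta$ and a pair $e\subseteq Z_{i-1}\cap Z_i$.
For this $e$, merge the coordinates $Z_{i-1}$ and $Z_i$ into one group $G$.
Then $\mathbf a_G=(\varphi_{i-1},\varphi_i)$ and $\mathbf a_G'=(\varphi_i,\varphi_{i+1})$.
These vectors have norm at most $\sqrt2$, and $|\mathbf a_G|^2|\mathbf a_G'|^2-(\mathbf a_G\cdot\mathbf a_G')^2=\eta^2$.
The merger therefore lowers our upper bound by
\[
2\bigl(|\mathbf a_G||\mathbf a_G'|-\mathbf a_G\cdot\mathbf a_G'\bigr)\ge\frac{\eta^2}2\ge c_*\sum_{i=0}^{p-1}(\varphi_{i+1}-\varphi_i)^2 .
\]
Different orbits use different coordinates, so these savings add up to give \eqref{eqn:pairs}.
\end{proof}

Put $\gamma_j:=\min\{\mu_\lambda:1\le d(\lambda)\le j\}$, with $\gamma_0:=\infty$.

\begin{proposition}\label{prop:bounded}
Let $k\ge1$ and $\varepsilon>0$, and let $n$ be large in terms of $s$, $k$ and $\varepsilon$.
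If $n-\kappa_1=k$, then
\begin{align*}
\mu_\kappa&\ge\min\{a_k\gamma,\ 2\gamma_{k-1}\}-\varepsilon\gamma,\\
\mu_{\kappa'}&\ge\min\{a_k\gamma,\ 2\gamma_{k-1},\ \mu_\kappa\}-\varepsilon\gamma .
\end{align*}
\end{proposition}

\begin{proof}
For the first inequality, take $\chi=1$, $\mu=\mu_\kappa$ and $\Gamma=2\gamma_{k-1}$.
We may then assume that $k\ge2$, since $\mu_{(n-1,1)}\ge\gamma$.
For the second, take $\chi=\sgn$, $\mu=\mu_{\kappa'}$ and $\Gamma=\min\{2\gamma_{k-1},\mu_\kappa\}$.
Suppose for a contradiction that $\mu<\min\{a_k\gamma,\Gamma\}-\varepsilon\gamma$.
In particular, $\mu\le2\gamma$.

Choose a unit eigenvector $f$, with eigenvalue $\mu$, in a copy of $V_\kappa\otimes\chi$ inside $\mathcal H_{[k]}$.
Since $V_\kappa$ does not occur in the representation on $(k-1)$-tuples, the sum of $f$ over any one coordinate is zero.
Call $B\subseteq[k]$ \emph{admissible} if it is non-empty or if $\chi=\sgn$.
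For admissible $B\ne[k]$, we have
\begin{equation}\label{eqn:independent}
\|(P_t\otimes P_t)f\|\le e^{-\Gamma t}.
\end{equation}
Indeed, if $B\ne\emptyset$, then $f$ is orthogonal to the constant functions in each tensor factor, and every other constituent of either factor has depth between $1$ and $k-1$.
If $B=\emptyset$, then the first factor is one-dimensional and $f$ lies in a copy of $V_\kappa$ in the second.

We now fix some constants, all depending only on $s$, $k$ and $\varepsilon$.
Put $L:=k2^k$ and $\eta_0:=(8(L+1)2^k)^{-1/2}$.
Choose $\tau$ with $e^{-\varepsilon\tau}\le\eta_0$, and put $\eta:=\eta_0e^{-2\tau}$.
Starting from $\delta_0:=1$, define
\[
M_l:=ks\,(Ls/\delta_l)^k,\qquad\delta_{l+1}:=\eta^2/(kM_l).
\]
We use the influences at time $t:=\tau/\gamma$.

Let $x\in X_{[k]}$.
There are at most $L$ numbers $I_D(x_D,x_j)$ with $D\subseteq[k]$ and $j\notin D$.
Choose $l\in\{0,\dots,L\}$ such that none of them lies in $[\delta_{l+1},\delta_l)$.
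Call $B$ \emph{closed} if $I_D(x_D,x_j)<\delta_l$ for all $D\subseteq B$ and $j\notin B$.
The set $[k]$ is closed, so we can choose a minimal closed admissible set $B$.
We call $(B,l)$ the \emph{type} of $x$.
By the choice of $l$, we have $I_B(x_B,x_j)<\delta_{l+1}$ for all $j\notin B$.

An admissible set $B'\subsetneq B$ is not closed, whereas $B$ is.
Hence $x_B$ belongs to the set $\mathcal F_{B,l}$ of tuples with the following property: for every admissible $B'\subsetneq B$, there exist $D\subseteq B'$ and $j\in B\setminus B'$ with $I_D(x_D,x_j)\ge\delta_l$.
We can reveal such a tuple one coordinate at a time.
By \eqref{eqn:influence}, there are at most $Ls/\delta_l$ choices of $(D,j,x_j)$ at each step.
If $\chi=\sgn$, we may start from $B'=\emptyset$, so $|\mathcal F_{B,l}|\le M_l$.
If $\chi=1$, we may start from any one coordinate, so at most $M_l$ tuples of $\mathcal F_{B,l}$ meet a given set of $s$ points.
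In both cases, $\mathcal F_{B,l}$ satisfies the hypothesis of Lemma~\ref{lem:decouple} with $M=M_l$.

Let $f_{B,l}$ be the restriction of $f$ to the tuples of type $(B,l)$.
For $B\ne[k]$, Lemma~\ref{lem:decouple} and \eqref{eqn:independent} give
\[
e^{-\mu t}\|f_{B,l}\|^2=\langle f,P_tf_{B,l}\rangle\le(e^{-\Gamma t}+\eta)\|f_{B,l}\| .
\]
Thus $\|f_{B,l}\|\le e^{-\varepsilon\tau}+e^{2\tau}\eta\le2\eta_0$.
There are at most $(L+1)2^k$ types, so $f_*:=\sum_lf_{[k],l}$ satisfies $\|f_*\|^2\ge1/2$.
It is supported on $\mathcal F_{[k],L}$, which has at most $nM_L$ elements, and at most $M_L$ elements if $\chi=\sgn$.

For a $k$-set $Z$, let $\varphi_0(Z)$ be the norm of the restriction of $f_*$ to the orderings of $Z$.
Put $\varphi_u:=P_u\varphi_0$, using the ordinary permutation action on $k$-sets.
By the triangle inequality,
\begin{equation}\label{eqn:lower}
\|\varphi_u\|_2\ge\|P_uf_*\|\ge\langle f,P_uf_*\rangle\ge e^{-\mu u}/2 .
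\end{equation}
On the other hand, $\|\varphi_u\|_1^2=\|\varphi_0\|_1^2\le|\mathcal F_{[k],L}|$.
Lemma~\ref{lem:pairs}, or \eqref{eqn:poincare} when $k=1$, gives
\[
\frac d{du}\|\varphi_u\|_2^2=-2\langle\varphi_u,H\varphi_u\rangle\le-2a_k\gamma\Bigl(\|\varphi_u\|_2^2-\frac{k^2M_L}n\Bigr).
\]
Hence $\|\varphi_u\|_2^2\le e^{-2a_k\gamma u}+k^2M_L/n$.
Take $u=\log8/(2\varepsilon\gamma)$, so that $e^{-2a_k\gamma u}\le e^{-2\mu u}/8$.
Comparing with \eqref{eqn:lower}, we obtain
\[
\frac{k^2M_L}n\ge\frac{e^{-2\mu u}}8\ge8^{-1-2/\varepsilon},
\]
which is false for large $n$.
\end{proof}

We can now combine the two ranges of depth.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:two}]
Put $k_0:=\lceil2/c_0\rceil$.
By Theorem~\ref{thm:linear}, we have $\mu_\lambda\ge2\gamma$ whenever $d(\lambda)>k_0$.
Let $0<\varepsilon\le1/4$, and take $n$ large enough for Proposition~\ref{prop:bounded} to apply to every $k\le k_0$.
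If $2\gamma_{k-1}\ge\gamma$, then the proposition gives $\mu_\lambda\ge(1-2\varepsilon)\gamma$ for all $\lambda$ of depth $k$.
By induction, $\gamma_k\ge(1-2\varepsilon)\gamma$ for all $k\le k_0$.
This proves Theorem~\ref{thm:two}.

Now take $\varepsilon=c_*/(4k_0^2)$, and suppose that $k=d(\lambda)$ satisfies $\lfloor s/2\rfloor+2\le k\le k_0$.
The proposition gives
\[
\mu_\lambda\ge\bigl(\min\{a_k,\,2-4\varepsilon\}-2\varepsilon\bigr)\gamma\ge(1+2\varepsilon)\gamma .
\]
Since $\gap(\nu)\le\gamma$, Theorem~\ref{thm:main} follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mix}]
By Fourier inversion, the left side is at most $\sum_{d(\lambda)\ge1}(\dim V_\lambda)^2e^{-t\mu_\lambda}$.
The representations with $n-\lambda_1=k$ all occur on $k$-tuples, so their dimensions sum to at most $n^k$.
The same holds for their conjugates.
By Theorem~\ref{thm:linear}, the sum is at most $2\sum_{k\ge1}n^{2k}n^{-3k}=2/(n-1)$.
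\end{proof}

\subsection{Shuffles whose gap lies at depth \texorpdfstring{$\lfloor s/2\rfloor$}{s/2}}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $K:=\Sym([w])\times\Sym([n]\setminus[w])$.
By Young's rule, $V_\lambda$ has a non-zero $K$-fixed vector if and only if $\lambda=(n-j,j)$ with $0\le j\le w$, and this vector is unique up to scale.
Let $\xi_j$ be such a real unit vector, and put $\phi_j(g):=\langle\xi_j,g\xi_j\rangle\in[-1,1]$.
The functions $\phi_j$ are constant on the double cosets of $K$.
These are represented by the involutions $g_i:=\prod_{a=1}^i(a\ \,w+a)$ with $0\le i\le w$, each of which moves at most $s$ points.

Define
\[
H_1:=\sum_{i=0}^w\frac{|Kg_iK|}{n!}\bigl(1+\phi_w(g_i)\bigr)(1-g_i).
\]
For $1\le j\le w$, Schur orthogonality gives
\[
\langle\xi_j,H_1\xi_j\rangle=\frac1{n!}\sum_{g\in\Sn}(1+\phi_w(g))(1-\phi_j(g))=
\begin{cases}
1,&j<w,\\
1-1/\dim V_{(n-w,w)},&j=w.
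\end{cases}
\]
Let $H_0$ be the sum of $1-g$ over the transpositions $g\in K$, and put $H:=RH_0+H_1$.
The kernel of $H_0$ consists of the $K$-fixed vectors.
As $R\to\infty$, it follows that $\mu_{(n-j,j)}\to\langle\xi_j,H_1\xi_j\rangle$ for $1\le j\le w$, and that $\mu_\lambda\to\infty$ for every other $\lambda\ne(n)$.
For large $R$, the minimum over $\lambda\ne(n)$ is therefore attained only at $(n-w,w)$.
This minimum is positive, so the moves generate $\Sn$ and $H$ is the Laplacian of an $s$-local shuffle.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} G. Alon, \emph{Spectral comparison on Specht modules and mixing of the interchange process}, arXiv:2610.22151.

\bibitem{AK} G. Alon and G. Kozma, \emph{Comparing with octopi}, Ann. Inst. Henri Poincar\'e Probab. Stat. 56 (2020), 2672--2685.

\bibitem{AKP} G. Alon, G. Kozma and D. Puder, \emph{On the Aldous--Caputo spectral gap conjecture for hypergraphs}, Math. Proc. Cambridge Philos. Soc. 179 (2025), 259--298.

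\bibitem{BBS} L. Babai, R. Beals and \'A. Seress, \emph{On the diameter of the symmetric group: polynomial bounds}, Proc. 15th ACM--SIAM Symposium on Discrete Algorithms, 2004.

\bibitem{CLR} P. Caputo, T. M. Liggett and T. Richthammer, \emph{Proof of Aldous' spectral gap conjecture}, J. Amer. Math. Soc. 23 (2010), 831--851.

\bibitem{CQS} P. Caputo, M. Quattropani and F. Sau, \emph{Aldous' spectral gap phenomena in stochastic exchange models}, arXiv:2609.10450.

\bibitem{CR} D. Carando and J. T. Rodr\'iguez, \emph{Symmetric multilinear forms on Hilbert spaces: where do they attain their norm?}, Linear Algebra Appl. 563 (2019), 178--192.

\bibitem{ER} P. Erd\H{o}s and R. Rado, \emph{Intersection theorems for systems of sets}, J. London Math. Soc. 35 (1960), 85--90.

\bibitem{Fi} H. Finner, \emph{A generalization of H\"older's inequality and some probability inequalities}, Ann. Probab. 20 (1992), 1893--1901.

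\bibitem{Fu} W. Fulton, \emph{Young Tableaux}, Cambridge University Press, 1997.

\bibitem{GZ2} G. Greaves and H. Zhu, \emph{Aldous property for full-flag Johnson graphs}, arXiv:2603.10406.

\bibitem{GZ} G. Greaves and H. Zhu, \emph{Spectral gap of biased adjacent-transposition chains}, arXiv:2603.26303.

\bibitem{HKS} J. Hermon, G. Kozma and J. Salez, \emph{Universality of cutoff for the exclusion process}, arXiv:2609.31187.

\bibitem{HP} J. Hermon and R. Pymar, \emph{A direct comparison between the mixing time of the interchange process with ``few'' particles and independent random walks}, preprint, 2021.

\bibitem{HS} J. Hermon and J. Salez, \emph{The interchange process on high-dimensional products}, Ann. Appl. Probab. 31 (2021), 84--98.

\bibitem{LXZ} Y. Li, B. Xia and S. Zhou, \emph{The second largest eigenvalue of some nonnormal Cayley graphs on symmetric groups}, J. Combin. Theory Ser. A.

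\bibitem{LZ} C. Lv and S. Zhou, \emph{The Aldous property for normal Cayley graphs on symmetric groups}, arXiv:2607.29018.

\bibitem{PP} O. Parzanchevski and D. Puder, \emph{Aldous's spectral gap conjecture for normal sets}, Trans. Amer. Math. Soc. 373 (2020), 7067--7086.

\bibitem{RS} M. Reed and B. Simon, \emph{Methods of Modern Mathematical Physics IV: Analysis of Operators}, Academic Press, 1978.

\end{thebibliography}

\end{document}
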